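\documentclass[reqno]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\om}{\omega}
\newcommand{\ti}{\mathrm i}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\con}{\leftrightarrow}

\begin{document}

\title[Exact connection probabilities for percolation]
{Exact connection probabilities for\\ critical bond percolation in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the connection probabilities of critical bond percolation on the square lattice. They all belong to $\Z[1/2,\sqrt3]$, and they are dyadic rationals when the vertices lie on a diagonal. This follows from a local formula, valid on isoradial graphs, whose basic ingredient is a multivariable extension of Andrews's determinant. We also give an explicit formula for the two-point function.
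\end{abstract}

\maketitle

\section{Introduction}

The numbers $2,5,20,132,\dots$ of cyclically symmetric plane partitions in a cube are given by Andrews's determinant evaluation \cite{a}
\begin{equation}\label{ad}
C_k=\det_{0\leq m,n\leq k-1}\left(\delta_{mn}+\binom{m+n}{n}\right)=\prod_{j=0}^{k-1}\frac{(3j+2)\,(3j)!\,j!}{(2j)!\,(2j+1)!}.
\end{equation}
Rosengren \cite{r} found a short proof of this identity, and of several relatives, by adapting an idea from the six-vertex model. The same matrix occurs in conjectures of Mitra and Nienhuis \cite{mn} on percolation on a cylinder. We will show that a multivariable version of \eqref{ad} determines the connectivities of critical bond percolation in the whole plane.

Let each bond of $\Z^2$ be open with probability $1/2$, independently, and write $x\con y$ if $x$ and $y$ are joined by an open path. This event depends on infinitely many bonds, and very few values of its probability are known. For nearest neighbours, duality gives $3/4$. The corresponding numbers for the triangular and hexagonal lattices were derived by Hu, Bl\"ote, Ziff and Deng \cite{h}. They also confirmed numerically the value $11/16$ for diagonal neighbours in $\Z^2$, which is predicted by one of the conjectures in \cite{mn}. Convergence to a conformally invariant scaling limit has recently been announced \cite{oa}, but such a result does not give the probabilities at finite distance.

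We will compute all of them. In Theorem \ref{zt} we find that \emph{every event determined by the connections between finitely many vertices of $\Z^2$ has probability $(a+b\sqrt3)/2^c$, with $a$, $b$, $c$ integers}. These integers are given by a finite recursion, and $b=0$ if the vertices lie on a diagonal. For instance,
\begin{subequations}\label{ex}
\begin{align}
\label{exa}\PP\big((0,0)\con(1,0)\con(1,1)\big)&=\frac{108\sqrt3-177}{16}=0.62884\dots,\\
\label{exb}\PP\big((0,0)\con(2,0)\big)&=\frac{6755-3888\sqrt3}{32}=0.64957\dots,\\
\label{exc}\PP\big((0,0)\con(2,2)\big)&=\frac{39311}{65536}=0.59983\dots.
\end{align}
\end{subequations}
The statement about diagonals is a whole-plane counterpart of Romik's rationality conjectures \cite{ro}, which concern points on the boundary of a half-plane or half-cylinder; see \cite{abc} for recent work on those. By \eqref{ex}, rationality fails in the plane for general configurations of points.

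Behind this result is a formula that holds for critical percolation on any isoradial graph without an infinite cluster. Remove from the plane a region bounded by two monotone paths. Theorem \ref{mt} gives the law of the connections made \emph{outside} the region, as an explicit trigonometric function of the directions of its sides. In particular, this law does not depend on the rest of the graph. Such locality is predicted by Baxter's $Z$-invariance \cite{b}. Explicit local formulas are known for the Green function and for dimers \cite{k}, and for the Ising model \cite{bt}. They rest on a free fermion structure which is not available for percolation. In the simplest case, our formula says that $k$ consecutive points along a diagonal of $\Z^2$ lie on $k$ different cluster boundaries with probability $C_k/2^{k^2}$. In Theorem \ref{tt} we deduce a closed formula for $\PP(x\con y)$, and more generally for the law of the number of cluster boundaries separating $x$ from $y$. It is a sum of exponentially many determinants, and we do not extract its behaviour at large distance.

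The proof starts on a cylinder of circumference $N+k$, with a parameter attached to each column. The main observation is that, as functions of $N$ and of the $N$ parameters away from the removed region, all the unnormalized probabilities lie in a space of dimension $2^{k-1}$, spanned by products of two Schur functions. The limit $N\to\infty$ then only requires Laplace's method.

Several of our tools come from earlier work. We use the polynomial ground state of Di Francesco and Zinn-Justin \cite{dz}. Proposition \ref{np} is a version for loops of Cantini's computation of emptiness formation probabilities in the XXZ chain \cite{c}. The functional equations in Proposition \ref{lp} are of the type introduced for that chain by Jimbo and Miwa \cite{jm}, and Theorem \ref{tt} is modelled on a formula of Kitanine, Maillet, Slavnov and Terras \cite{kmst} for its spin correlations. The recursions in \S\ref{cs} and the bases in \S\ref{ts} are familiar from the theory of form factors \cite{s}.

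\section{Preliminaries on percolation and link patterns}

Throughout, we write
$$\om=e^{2\pi\ti/3},\qquad [\theta]=\sin\frac\theta3,\qquad p(\theta)=\frac{[\theta]}{[\pi+\theta]}=1-p(\pi-\theta).$$

Consider a locally finite tiling of the plane by unit rhombi, meeting side to side, with its vertices properly coloured black and white. In each rhombus, independently, exactly one diagonal is declared open. The diagonal joining two corners of angle $\theta$ is chosen with probability $p(\theta)$. The black diagonals are the bonds of an \emph{isoradial graph}, and we have defined critical bond percolation on that graph. The tiling by squares gives $\Z^2$ with $p=1/2$. Rhombi with angles $\pi/3$ and $2\pi/3$ give the triangular and hexagonal lattices, with $p=2\sin(\pi/18)$ and $1-2\sin(\pi/18)$.

We always assume that there is almost surely no infinite open cluster. This holds for the three lattices just mentioned and, more generally, for tilings with the bounded-angles and square-grid properties \cite{gm}. In each rhombus, draw the two arcs that join midpoints of adjacent sides without crossing the open diagonal. These arcs form closed \emph{loops}, the boundaries of the clusters.

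A path of sides is \emph{monotone} if each side points strictly to the right. The \emph{angle} of such a side is measured clockwise from the horizontal and lies in $(-\pi/2,\pi/2)$. We are free to rotate the tiling before applying this definition. A \emph{lens} consists of two monotone paths with the same endpoints, one weakly above the other. If they coincide, we speak of a \emph{slit}.

If the paths differ, some rhombus between them has both its upper sides on the upper path. Indeed, along a maximal stretch where the paths are apart, each side of the upper path is the left or the right upper side of a rhombus. The first is a left side and the last a right side, and a left side followed by a right side belong to the same rhombus. Thus, we can move one path to the other by passing one rhombus at a time. In particular, they have the same number $k$ of sides.

Cut the plane along both paths and discard the rhombi between them. Together with the point at infinity, what remains is a disc with $2k$ sides. We number them clockwise, starting at the left endpoint. If the upper path has angles $\alpha_1,\dots,\alpha_k$ and the lower path $\beta_1,\dots,\beta_k$, the \emph{angles of the lens} are
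$$(\alpha_1,\dots,\alpha_{2k})=(\alpha_1,\dots,\alpha_k,\beta_k+\pi,\dots,\beta_1+\pi).$$
The arcs in the disc join the $2k$ sides in pairs. We call this pairing the \emph{exterior pattern}. An open path cannot cross a strand of arcs, and each strand has an open path along either side. Hence, two black boundary vertices are connected outside the lens if and only if they lie in the same face of the exterior pattern.

A \emph{link pattern} of size $L=2n$ is a non-crossing pairing of $1,\dots,L$. Its pairs are called arches. We write $\nu$ for the nested pattern, with arches $(j,L+1-j)$. The operator $e_i$ joins $i$ to $i+1$ and joins their former partners to each other. The operator $\rho$ moves each point $j$ to $j+1$ modulo $L$, and $\varphi$ inserts a new arch $(1,2)$ to the left of a pattern. On linear combinations of link patterns, let
$$R_i(\theta)=1-p(\theta)+p(\theta)e_i.$$
These operators satisfy the Yang--Baxter equation and $R_i(\theta)R_i(-\theta)=1$. If we attach the variable $z_j=e^{2\ti\alpha_j/3}$ to the angle $\alpha_j$, then
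$$R_i(\alpha_{i+1}-\alpha_i)=\frac{\om z_{i+1}-\om^{-1}z_i+(z_{i+1}-z_i)e_i}{\om z_i-\om^{-1}z_{i+1}}.$$

We need the products
$$V(z)=\prod_{i<j}(z_j-z_i),\qquad \Delta(z)=\prod_{i<j}(\om z_i-\om^{-1}z_j),\qquad D(z)=\prod_{i<j}(z_i^2+z_iz_j+z_j^2)$$
and the Schur function
$$S(z_1,\dots,z_L)=s_{(n-1,n-1,\dots,1,1,0,0)}(z)=\frac{\det_{1\leq i,j\leq L}\big(z_i^{d_{j-1}}\big)}{V(z)},$$
where $(d_0,d_1,\dots)=(0,1,3,4,6,7,\dots)$. By \cite{dz}, see also \cite{z}, there are vectors $\Psi=\sum_\pi\Psi_\pi\,\pi$, whose components are polynomials of degree at most $n-1$ in each of $z_1,\dots,z_L$, such that
\begin{subequations}
\begin{align}
\label{pe}\Psi(\dots,z_{i+1},z_i,\dots)&=R_i(\alpha_{i+1}-\alpha_i)\Psi(z),\\
\label{pc}\Psi(z_L,z_1,\dots,z_{L-1})&=\rho\Psi(z),\\
\label{pr}\Psi(\om^{-1}t,\om t,z_3,\dots,z_L)&=\prod_{j=3}^L(z_j-t)\,\varphi\Psi(z_3,\dots,z_L),\\
\label{ps}\sum_\pi\Psi_\pi(z)&=S(z),\\
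\label{pn}\Psi_\nu(z)&=\pm\Delta(z_1,\dots,z_n)\Delta(z_{n+1},\dots,z_L).
\end{align}
\end{subequations}
The vector $\Psi^*(z)=(z_1\dotsm z_L)^{n-1}\Psi(z_1^{-1},\dots,z_L^{-1})$ has the same properties, with the argument of $R_i$ negated and $\om$ replaced by $\om^{-1}$.

\begin{lemma}\label{pl}
If all $\alpha_j$ lie in $(-\pi/2,\pi/2)$ and $S(z)\neq0$, then $\Psi(z)/S(z)$ and $\Psi^*(z)/S(z)$ are probability vectors.
\end{lemma}

\begin{proof}
It suffices to treat $\Psi$ and, by continuity, distinct angles. If $\alpha_1<\dots<\alpha_L$, then $\Psi$ is fixed by the stochastic matrix $\rho R_{L-1}(\alpha_L-\alpha_1)\dotsm R_1(\alpha_2-\alpha_1)$. The steps $\rho$ and $\rho e_1$ have positive probability, so the pattern $(1,2)(3,4)\dotsm$ can be reached from every state. The fixed vectors are therefore multiples of a single probability vector. Any other ordering of the angles is reached from the increasing one by applying stochastic matrices $R_i$.
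\end{proof}

We will often consider vectors $\Phi$ that satisfy \eqref{pe} and are rational in the variables $s_j=e^{\ti\alpha_j/3}$. If $\tau_i$ interchanges $\alpha_i$ and $\alpha_{i+1}$, then \eqref{pe} can be written
\begin{equation}\label{ei}
\sum_{\pi':\,e_i\pi'=\pi}\Phi_{\pi'}=E_i\Phi_\pi,\qquad E_i=\frac{(\om z_i-\om^{-1}z_{i+1})\tau_i-(\om z_{i+1}-\om^{-1}z_i)}{z_{i+1}-z_i},
\end{equation}
where the division is performed last. The following consequence is standard.

\begin{lemma}\label{tl}
Every component of such a vector is obtained from $\Phi_\nu$ by applying an integer linear combination of products of the $E_i$.
\end{lemma}

\begin{proof}
We use descending induction on the total length of the arches. A pattern $\pi_0\neq\nu$ has two arches $(l,i)$ and $(i+1,m)$ with $l<i<i+1<m$. The pattern $\pi=e_i\pi_0$ has larger total length. Any solution of $e_i\pi'=\pi$ other than $\pi$ and $\pi_0$ arises from $\pi$ by reconnecting $(i,i+1)$ with an arch entirely to its left or right, which increases the total length further. We can thus solve \eqref{ei} for $\Phi_{\pi_0}$.
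\end{proof}

\section{A cylinder with a hole}\label{cs}

Fix $k\geq1$ and $a\in\{k,k+1\}$, and let $N\geq0$ have the same parity as $a$. Given link patterns $\pi$ and $\pi'$ of sizes $N+a$ and $N+2k-a$, draw $\pi$ above $\pi'$, identify their first $N$ points and erase all closed loops. Number the remaining points of $\pi$ from left to right, and then those of $\pi'$ from right to left. This gives a link pattern $\pi\circ\pi'$ of size $2k$. Extending bilinearly, we define
$$\Gamma^a_N(z;w)=\Psi(z_1,\dots,z_N,w_1,\dots,w_a)\circ\Psi^*(z_1,\dots,z_N,w_{2k},\dots,w_{a+1}).$$

Let $\mathcal V$ be the vector space over $\mathbb C(w_1,\dots,w_{2k})$ of all sequences $(P_N)_{N\equiv a\bmod 2}$, where $P_N$ is a symmetric polynomial in $z_1,\dots,z_N$, of degree at most $N+k-2$ in each variable, and
\begin{equation}\label{vr}
P_N(\om^{-1}t,\om t,z_3,\dots,z_N)=\prod_{j=3}^N(z_j-t)^2\prod_{j=1}^{2k}(w_j-t)\,P_{N-2}(z_3,\dots,z_N).
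\end{equation}

Each component of $\Gamma^a$ belongs to $\mathcal V$. The degree bound is clear. Symmetry follows from \eqref{pe} and $R_i(\theta)R_i(-\theta)=1$, since $(e_i\pi)\circ\pi'=\pi\circ(e_i\pi')$ for $i<N$. To check \eqref{vr}, let $(z_1,z_2)=(\om^{-1}t,\om t)$. Then $\Psi=e_1\Psi$ by \eqref{pr}, so we may replace $\Psi^*$ by $e_1\Psi^*$. At this point, the operator $R_1$ acting on $\Psi^*$ reduces to $e_1$. Hence, $e_1\Psi^*=\Psi^*(\om t,\om^{-1}t,\dots)$, and we can apply \eqref{pr} to both factors.

By \eqref{pr} and \eqref{ps}, $\mathcal V$ also contains the sequences
$$P^I_N=S(z,w_I)\,S(z,w_J),$$
where $I\subseteq\{1,\dots,2k\}$ has $a$ elements and $J$ is its complement.

\begin{proposition}\label{sp}
The space $\mathcal V$ has dimension $2^{k-1}$ and is spanned by the $P^I$. An element of $\mathcal V$ is determined by its terms with $N\leq k$.
\end{proposition}

\begin{proof}
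By \eqref{vr} and symmetry, the first non-zero term $P_N$ of a sequence in $\mathcal V$ is divisible by $D(z)$. The quotient is symmetric and has degree at most $k-N$ in each variable. Such polynomials form a space of dimension $\binom kN$. This proves the last statement and gives
$$\dim\mathcal V\leq\sum_{N\equiv a\bmod2}\binom kN=2^{k-1}.$$

We show by induction on $k$ that, for both values of $a$, the $P^I$ span a space of dimension at least $2^{k-1}$. This is clear for $k=1$. For $k\geq2$, put $(w_{2k-1},w_{2k})=(\om^{-1}t,\om t)$, which cannot increase the rank.

First let $2k-1$ and $2k$ both belong to $J$ if $a=k$, and both to $I$ if $a=k+1$. Up to a non-zero scalar, $P^I$ is then $\prod_j(z_j-t)$ times a sequence of the same kind with $k$ replaced by $k-1$. This gives $2^{k-2}$ independent sequences, all vanishing at $z_1=t$.

Next, let $2k-1\in I$ and $2k\in J$. At $z_1=t$, both Schur functions can be reduced. Up to a non-zero scalar, $P^I$ becomes $\prod_{j\geq2}(z_j-\om t)(z_j-\om^2t)$ times a sequence of the same kind in $z_2,\dots,z_N$, with $(k,a)$ replaced by $(k-1,a-1)$. This gives $2^{k-2}$ sequences that remain independent at $z_1=t$. The two families together are independent.
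\end{proof}

We conclude that
\begin{equation}\label{ge}
\Gamma_N^a(z;w)=\sum_{|I|=a}c_I(w)\,S(z,w_I)\,S(z,w_J),
\end{equation}
where the vectors $c_I$ are rational in $w$ and depend neither on $z$ nor on $N$. For one component, we need the coefficients explicitly.

\begin{proposition}\label{np}
The component of $\Gamma_N^k$ at $\nu$ equals
$$\pm\Delta(w_1,\dots,w_k)\Delta(w_{k+1},\dots,w_{2k})\,Q_N,$$
where the sign depends only on $k$ and
$$Q_N=\sum_{|I|=k}\frac{\prod_{j\in J}w_j}{\prod_{i\in I,\,j\in J}(w_j-w_i)}\,S(z,w_I)\,S(z,w_J).$$
\end{proposition}

\begin{proof}
Both sides lie in $\mathcal V$, so we may assume that $N\leq k$. If $\pi\circ\pi'=\nu$, each of the $k$ strands passes through one of the $N$ identified points. This is impossible for $N<k$, and for $N=k$ it means that $\pi=\pi'=\nu$. By \eqref{pn}, it remains to show that $Q_N=0$ for $N<k$ and that $Q_k=\pm D(z)$.

The function $Q_N$ is symmetric in $w$, with at most simple poles at $w_i=w_j$, so it is a polynomial. Its degree in each $w_j$ is at most $(N-k)/2$, which proves the first claim. For the second, consider the $4k\times4k$ matrix with columns
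$$(z^{d_j},0,w^{d_j})^T,\qquad(0,z^{d_j+1},w^{d_j+1})^T,\qquad 0\leq j<2k,$$
where $z^d=(z_1^d,\dots,z_k^d)$ and $w^d=(w_1^d,\dots,w_{2k}^d)$. By Laplace expansion, its determinant is $\pm z_1\dotsm z_k\,V(z)V(z,w)\,Q_k$. Now add the second block of rows to the first. Each exponent $3l+1$ occurs in two columns, whose difference is $(0,z^{3l+1},0)^T$. Subtracting these columns gives a block triangular matrix, with determinant $\pm V(z,w)\det(z_i^{3l+1})$. Thus, $Q_k=\pm V(z^3)/V(z)=\pm D(z)$.
\end{proof}

\section{The local formula}

We now let $N\to\infty$, with all but finitely many $z_j$ equal to $1$. We will twice use the following consequence of Cauchy's integral formula. If $h_M$ and $H\not\equiv0$ are holomorphic on a domain and $Hh_M$ converges locally uniformly, then so does $h_M$. Let
$$\chi(s,t)=\frac{s^3-t^3}{s^2-t^2}.$$
Much more general results than the next lemma are known for Schur functions \cite{gp}, but a direct proof gives the range of angles that we need.

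\begin{lemma}\label{al}
There is a domain $U$, with $(-\pi,\pi)\subset U\subset\{|\operatorname{Re}\alpha|<\pi\}$, such that
$$S(\underbrace{1,\dots,1}_M,s_1^2,\dots,s_r^2)=c_{M,r}\prod_{j=1}^rf_M(\alpha_j)\left(\prod_{i<j}\chi(s_i,s_j)+o(1)\right)$$
locally uniformly in $U^r$, as $M\to\infty$ with $M+r$ even. Here, $s_j=e^{\ti\alpha_j/3}$, the constants $c_{M,r}$ are non-zero, and the holomorphic functions $f_M$ have no zeros in a given compact subset of $U$ when $M$ is large.
\end{lemma}

\begin{proof}
Let $F_M(w)$ be the divided difference of $d\mapsto w^d$ at $d_0,\dots,d_M$. It has a zero of order exactly $M$ at $w=1$. Replacing the powers $w^{d_j}$ by $F_j(w)$ in the determinant defining $S$ gives
\begin{equation}\label{sf}
S(1,\dots,1,w_1,\dots,w_r)=\mathrm{const}\cdot\frac{\det_{1\leq i,j\leq r}\big(F_{M+j-1}(w_i)\big)}{V(w)\prod_i(w_i-1)^M}.
\end{equation}
The Laplace transform of $F_M(e^v)$ is $\prod_{j=0}^M(x-d_j)^{-1}$. Separating even and odd $j$, we see that $F_M(e^v)$ is proportional to the convolution of $(e^{3v}-1)^{\lfloor M/2\rfloor}$ and $e^v(e^{3v}-1)^{\lfloor(M-1)/2\rfloor}$. For $v=2\ti\alpha/3$, this means that $F_M$ is proportional to $\alpha(e^{\ti\alpha}-1)^{M-1}J_M(\alpha)$, where
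$$J_M(\alpha)=\int_0^1g(1-t)^{\lfloor M/2\rfloor}g(t)^{\lfloor(M-1)/2\rfloor}e^{2\ti\alpha t/3}\,dt,\qquad g(t)=\frac{e^{2\ti\alpha t}-1}{e^{\ti\alpha}-1}.$$
We have $g(1/2)=1$ and
$$g(t)g(1-t)=1-\frac{\sin^2(\alpha(t-1/2))}{\sin^2(\alpha/2)}.$$
It follows that $|g(t)g(1-t)|\leq1-c(t-1/2)^2$ with $c>0$, locally uniformly in a neighbourhood $U$ of $(-\pi,\pi)$. Substituting $t=1/2+u/\sqrt M$, dominated convergence gives
$$\sqrt M\,J_M(\alpha)\longrightarrow\sqrt{2\pi}\,e^{\ti\alpha/3}\,\frac{\sin(\alpha/2)}\alpha\neq0.$$
Hence, after multiplication by suitable constants, $F_{M+j}/F_M\to(e^{\ti\alpha}-1)^j$. Let $f_M=F_M(w)/(w-1)^M$ and divide row $i$ in \eqref{sf} by $F_M(w_i)$. The rescaled determinant tends to $V(s_1^3,\dots,s_r^3)$. Division by $V(w)$ preserves locally uniform convergence, and the result follows.
\end{proof}

Given $\alpha_1,\dots,\alpha_{2k}$, put $\gamma_j=\alpha_j$ for $j\leq a$ and $\gamma_j=\alpha_j-\pi$ for $j>a$. Let $\sigma_j=e^{\ti\gamma_j/3}$ and $w_j=\sigma_j^2$, and normalize $\Gamma_N^a$ as
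$$\Theta_N^a=\frac{\Gamma^a_N(z;w)}{S(z,w_1,\dots,w_a)\,S(z,w_{a+1},\dots,w_{2k})}.$$
Suppose that all $\gamma_j\in U$, that a fixed number of the $z_j$ have fixed angles in $(-\pi,\pi)$, and that the others equal $1$. We insert Lemma \ref{al} in \eqref{ge}. No factor $\chi$ vanishes, since the real parts of the angles differ by less than $2\pi$. The constants, the functions $f_M$ and all factors $\chi$ involving some $z_j$ are the same for every $I$, so they cancel. Therefore,
\begin{equation}\label{lim}
\Theta_N^a\longrightarrow\Theta^a(\alpha)=\sum_{|I|=a}c_I(w)\frac{X_I}{X_{\{1,\dots,a\}}},\qquad X_I=\prod_{\substack{i<j\\ i,j\in I}}\chi(\sigma_i,\sigma_j)\prod_{\substack{i<j\\ i,j\in J}}\chi(\sigma_i,\sigma_j).
\end{equation}
On compact sets, $\Theta_N^a$ is holomorphic for large $N$. Thus, the convergence is locally uniform, and the limit is holomorphic, even at poles of the $c_I$. Note that $\Theta^a$ is rational in the $e^{\ti\alpha_j/3}$ and independent of $z$.

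\begin{proposition}\label{lp}
The rational functions $\Theta^k$ and $\Theta^{k+1}$ coincide. Denoting them by $\Theta$, we have
\begin{align}
\label{te}\Theta(\dots,\alpha_{i+1},\alpha_i,\dots)&=R_i(\alpha_{i+1}-\alpha_i)\Theta(\alpha),\qquad1\leq i<2k,\\
\label{tc}\Theta(\alpha_2,\dots,\alpha_{2k},\alpha_1+2\pi)&=\rho^{-1}\Theta(\alpha).
\end{align}
Moreover, with $\lambda=(k,k-1,k-1,\dots,1,1,0)$,
\begin{equation}\label{tn}
\Theta_\nu(\alpha)=\frac{s_\lambda(\sigma_1,\dots,\sigma_{2k})}{\prod_{i\leq k<j}(\sigma_i+\sigma_j)}\prod_{\substack{i<j\leq k\\ \text{\emph{or} }k<i<j}}\frac{\sin\big((\pi+\alpha_j-\alpha_i)/6\big)}{\sin\big((2\pi+\alpha_j-\alpha_i)/6\big)},
\end{equation}
where $\sigma_j=e^{\ti\alpha_j/3}$ for $j\leq k$ and $\sigma_j=e^{\ti(\alpha_j-\pi)/3}$ for $j>k$.
\end{proposition}

\begin{proof}
By \eqref{pe}, $\Theta^a_N$ and hence $\Theta^a$ satisfy \eqref{te} for $i\neq a$.

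Take $a=k+1$ and $0<\alpha_{k+1}<\pi$, and give $z_1$ the angle $\alpha_{k+1}-\pi$. Then $z_1=\om^2w_{k+1}$. By \eqref{pc} and \eqref{pr}, the upper pattern has an arch from its last point to its first. In the gluing, this arch merely turns the first point of the lower pattern into the free point number $k+1$. Rotating the lower pattern by \eqref{pc}, we obtain $\Theta_N^{k+1}=\Theta_{N-1}^k$, where the right-hand side has the same $\alpha_j$ and the variables $z_2,\dots,z_N$. In the limit, $\Theta^{k+1}=\Theta^k$ on an open set of real angles, hence identically. This proves \eqref{te} for all $i$.

If instead $-\pi<\alpha_1<0$ and $z_N$ has the angle $\alpha_1+\pi$, the upper pattern has the arch $(N,N+1)$. Then $\rho^{-1}\Theta_N^{k+1}$ equals $\Theta_{N-1}^k$ at $(\alpha_2,\dots,\alpha_{2k},\alpha_1+2\pi)$, which gives \eqref{tc}.

Finally, we insert Proposition \ref{np} in \eqref{lim}. By Laplace expansion,
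$$\sum_{|I|=k}\frac{X_I\prod_{j\in J}w_j}{\prod_{i\in I,\,j\in J}(w_j-w_i)}=\pm\frac{\det\big(\sigma_i^{3l}\,\big|\,\sigma_i^{3l+2}\big)_{1\leq i\leq2k,\ 0\leq l<k}}{V(w)}=\pm\frac{s_\lambda(\sigma)}{\prod_{i<j}(\sigma_i+\sigma_j)}.$$
If $i<j$ lie in the same half and $\theta=\alpha_j-\alpha_i$, then
\begin{equation}\label{tr}
\frac{\om w_i-\om^{-1}w_j}{\ti(\sigma_i+\sigma_j)\chi(\sigma_i,\sigma_j)}=\frac{2[\pi+\theta]\sin(\theta/6)}{\sin(\theta/2)}=\frac{\sin((\pi+\theta)/6)}{\sin((2\pi+\theta)/6)}.
\end{equation}
This proves \eqref{tn} up to a constant sign. When all $\sigma_j=1$, the left-hand side of \eqref{tn} is non-negative by Lemma \ref{pl}, and the right-hand side is positive.
\end{proof}

By Lemma \ref{tl}, \eqref{te} and \eqref{tn} determine all components of $\Theta$. In particular, $\Theta$ is unchanged if the same number is added to every angle.

We can now return to percolation. Fix a lens in a rhombic tiling, and a large number $r$. De Tili\`ere has shown that any finite simply connected part of a rhombic tiling of the plane can be completed, by adding finitely many rhombi, to a tiling of a convex polygon \cite{t}. Let $Z$ be such a polygon, which agrees with our tiling up to distance $r$ from the lens. After a small rotation, no side in $Z$ is vertical. Every vertex except the rightmost one then has a side pointing to the right, and similarly to the left. We can therefore extend the two paths of the lens, by common monotone pieces, to the extreme vertices of $Z$.

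Let the variables $z$ consist of those attached to the added pieces, together with $M$ copies of $1$. Consider the vector $\Psi/S$ for the upper boundary of $Z$ followed by these $M$ copies. By Lemmas \ref{pl} and \ref{al}, it is a probability vector for large $M$ of the correct parity. Move the upper boundary down to the extended upper path, one rhombus at a time. Each move interchanges two angles $\alpha_i<\alpha_{i+1}$, and $\theta=\alpha_{i+1}-\alpha_i$ is the angle at the left and right corners of the rhombus. By \eqref{pe}, the vector is multiplied by $R_i(\theta)$. This is precisely the effect of attaching the random arcs of that rhombus. The same argument applies to $\Psi^*/S$ and the lower boundary.

Using also \eqref{pc}, we conclude that $\Theta_N^k$ is the law of the exterior pattern when the configuration outside $Z$ is replaced by an independent random pairing of the sides of $Z$. Its total variation distance from the true law is at most the probability that a strand starting on the lens reaches distance $r$. Let first $M\to\infty$, using \eqref{lim}, and then $r\to\infty$. Since all loops are finite, we obtain our main result.

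\begin{theorem}\label{mt}
Consider critical bond percolation on an isoradial graph, with almost surely no infinite cluster. The exterior pattern of a lens with angles $\alpha_1,\dots,\alpha_{2k}$ equals $\pi$ with probability $\Theta_\pi(\alpha)$. Here, $\Theta_\nu$ is given by \eqref{tn}, and the other components are obtained from it by the recursion \eqref{ei}.
\end{theorem}

For a straight slit, all $\sigma_j=1$, and the exterior pattern is $\nu$ if and only if the $k$ sides meet $k$ different loops. By Weyl's dimension formula and \eqref{ad}, $s_\lambda(1,\dots,1)=3^{k(k-1)/2}C_k$, cf.\ \cite{o}. This event thus has probability $C_k/2^{k^2}$, as stated in the introduction.

\section{The square lattice}

For the tiling by squares, an $m\times n$ rectangle of tiles is a lens with $k=m+n$. After a common shift, its angles are $0$, $\pi/2$, $\pi$, $3\pi/2$, with multiplicities $m$, $n$, $m$, $n$. The case $n=0$ is a slit along a diagonal of $\Z^2$. Put
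$$\OO=\begin{cases}\Z[1/2,e^{\ti\pi/6}],&n>0,\\ \Z[1/2,\om],&n=0,\end{cases}\qquad\eta=1-\om.$$
In both cases, $\eta$ is a prime element of $\OO$, and $3=-\om^2\eta^2$. The denominator of \eqref{tn} contains a high power of $\eta$, and we must show that it cancels.

Call a rational function of $s_1,\dots,s_{2k}$ \emph{integral} if, for every rearrangement $(a_1,\dots,a_{2k})$ of the angles of the rectangle, the substitution
$$s_j=e^{\ti a_j/3}(1+\eta u_j)$$
turns it into an element of $\OO[[u_1,\dots,u_{2k}]]$.

\begin{lemma}\label{il}
All components of $\Theta$ are integral.
\end{lemma}

\begin{proof}
We first check that $E_i$ preserves integrality. If $|a_{i+1}-a_i|$ is $\pi/2$ or $3\pi/2$, then $z_{i+1}-z_i$ is a unit in $\OO[[u]]$. In the other cases, both coefficients in the numerator of \eqref{ei} are divisible by $\eta$. If $|a_{i+1}-a_i|=\pi$, the denominator is $\eta$ times a unit. If $a_i=a_{i+1}$, it is $\eta(u_{i+1}-u_i)$ times a unit, and the numerator of $E_if$ is antisymmetric in $u_i$ and $u_{i+1}$. By Lemma \ref{tl}, it is now enough to consider $\Theta_\nu$.

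Up to a sixth root of unity, \eqref{tn} equals
\begin{equation}\label{ta}
s_\lambda(\sigma)\prod_{\substack{i<j\leq k\\ \text{or }k<i<j}}(s_i-e^{\ti\pi/3}s_j)\Big/\prod_{i<j}(s_i-\om s_j).
\end{equation}
If $a_i\neq a_j$, the value of $\om s_j/s_i$ at $u=0$ is a root of unity of order $2$, $4$, $6$ or $12$, so $s_i-\om s_j$ is a unit. If $a_i=a_j$, it is $\eta$ times a unit. The denominator of \eqref{ta} is thus $\eta^{m(m-1)+n(n-1)}$ times a unit. In the numerator, $s_i-e^{\ti\pi/3}s_j$ is divisible by $\eta$ when $|a_i-a_j|=\pi$.

To treat the Schur function, divide the indices into classes according to the value of $\sigma_j^3$ at $u=0$. In each class, $\sigma_j=c(1+\eta v_j)$, where $c$ is a fourth root of unity depending only on the class and $v_j\in\OO+\OO u_j$. Regard the $v_j$ as indeterminates. We have $(1+\eta v)^3=1+\eta^3G(v)$ and $(1+\eta v)^2=1+\eta H(v)$, with $G,H\in\OO[v]$. Hence, row $j$ of the determinant $\det(\sigma_j^{3l}\,|\,\sigma_j^{3l+2})=\pm V(\sigma)s_\lambda(\sigma)$ has the form
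$$\sum_{l\geq0}\eta^{3l}G(v_j)^l\big(A_l+\eta H(v_j)B_l\big),$$
where the row vectors $A_l$ and $B_l$ have entries in $\OO$ and depend only on the class. In a non-zero term of the multilinear expansion, the rows of one class use different vectors. A class of size $r$ therefore contributes a power of $\eta$ with exponent at least
$$d_0+\dots+d_{r-1}\geq\binom r2+\frac{r(r-2)}4.$$
Its contribution to $V(\sigma)$ is exactly $\binom r2$, and differences between variables from different classes are prime to $\eta$. Consequently, each class contributes at least $r(r-2)/4$ to the exponent of $\eta$ in $s_\lambda(\sigma)$.

Suppose that $x$ of the angles $a_1,\dots,a_k$ equal $0$ and $y$ of them equal $\pi$. The indices with angle $0$ or $\pi$ form two classes, of sizes $m\pm(x-y)$. Their total contribution to the numerator of \eqref{ta} is at least
$$xy+(m-x)(m-y)+\frac{m^2+(x-y)^2}2-m=m(m-1)+\frac{(m-x-y)^2}2.$$
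In the same way, the remaining indices contribute at least $n(n-1)$.
\end{proof}

Taking constant terms, the probability of each exterior pattern lies in $\OO\cap\mathbb R$. Any finite set of vertices and bonds is contained in a rectangle. Their connections are determined by the exterior pattern and by the $mn$ bonds inside, which are independent of it. For vertices on a diagonal, we can use a slit. This proves the following result.

\begin{theorem}\label{zt}
For critical bond percolation on $\Z^2$, let $\mathcal E$ be a finite Boolean combination of events $\{x\con y\}$ and $\{e\text{ is open}\}$. Then
$$\PP(\mathcal E)\in\Z[1/2,\sqrt3].$$
If $\mathcal E$ only involves connections between vertices on one diagonal, then $\PP(\mathcal E)\in\Z[1/2]$.
\end{theorem}

The tiling for the triangular and hexagonal lattices is a subdivision of the honeycomb, and a parallelogram of hexagons is a lens whose angles are multiples of $\pi/3$. By Theorem \ref{mt} and \eqref{ta}, all connection probabilities on these two lattices lie in $\mathbb Q(e^{\ti\pi/9})\cap\mathbb R$, the cubic field generated by the critical probability.

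Let us indicate how \eqref{ex} is obtained. We write $\langle a_1,\dots,a_k\,|\,a_{k+1},\dots,a_{2k}\rangle$ for the value of \eqref{tn} at $\alpha_j=\pi a_j/2$. It is conveniently computed from \eqref{ld} below. First, $\langle0,0\,|\,2,2\rangle=5/16$, so $\PP((0,0)\con(1,1))=11/16$. Next, remove the two bonds of the path $(0,0),(1,0),(1,1)$. The probability that its endpoints are connected to each other but not to its midpoint is
$$W=\langle0,1,2\,|\,2,3,4\rangle=47-27\sqrt3,$$
and \eqref{exa} equals $11/16-W/4$.

For \eqref{exb}, remove the four bonds at $(1,0)$ and consider the partition of its four neighbours into clusters. Let $P_1$, $P_2$, $P_2'$, $P_{22}$, $P_3$, $P_4$ be the probability of a given partition in which, respectively, no two vertices, one adjacent pair, one opposite pair, two pairs, three vertices or all four are joined. By Theorem \ref{mt}, \eqref{te} and \eqref{tc},
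\begin{align*}
P_{22}&=\langle0,1,1,2\,|\,2,3,3,4\rangle=5986-3456\sqrt3,\\
P_2'&=\langle0,0,1,1\,|\,2,2,3,3\rangle=(82944\sqrt3-143663)/16,\\
P_2'+P_3/2&=\langle0,0,1,2\,|\,1,2,3,3\rangle=9(1056\sqrt3-1829)/8,\\
P_2'+P_3+P_4/4&=\langle-1,0,1,2\,|\,1,2,3,4\rangle=(2592\sqrt3-4487)/16.
\end{align*}
Restoring two of the bonds gives $W=P_2+P_{22}+P_3+P_4/4$, and $P_1$ follows by normalization. The probability \eqref{exb} is then
$$\frac14P_1+\frac32P_2+\frac54P_2'+\frac98P_{22}+\frac{23}8P_3+P_4.$$
A similar computation for the straight slit with $k=4$ gives \eqref{exc}. It also shows that two, three and four consecutive sides meet a single loop with probabilities $11/16$, $53/128$ and $9965/32768$. These are the limits of the expressions conjectured for finite cylinders in \cite{mn}.

\section{The two-point function}\label{ts}

For two vertices, the recursion in Theorem \ref{mt} can be avoided. We first write \eqref{tn} as a determinant. For two $k$-tuples $\sigma$ and $\tau$,
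\begin{equation}\label{ld}
\frac{s_\lambda(\sigma,\tau)}{\prod_{a,b}(\sigma_a+\tau_b)}=\frac{\prod_{a,b}\chi(\sigma_a,\tau_b)}{V(\sigma)V(\tau)}\det_{1\leq a,b\leq k}\left(\frac1{\chi(\sigma_a,\tau_b)}\right),
\end{equation}
cf.\ \cite{o}. To see this, take the alternant for $s_\lambda$, with columns $x^{3l}$ and $x^{2}x^{3l}$, and replace the powers of $x^3$ by the Lagrange polynomials $\ell_b(x^3)$ for the nodes $\tau_1^3,\dots,\tau_k^3$. It then reduces to $\pm V(\tau^3)^2\det\big((\sigma_a^2-\tau_b^2)\ell_b(\sigma_a^3)\big)$, which gives \eqref{ld} up to sign. The sign is correct, since both sides tend to $1$ when $\tau=\sigma$ and all $\sigma_{a+1}/\sigma_a\to0$.

Let
$$K(\theta)=\frac{3\sin(\theta/3)}{2\sin(\theta/2)},\qquad K(0)=1.$$
If $\gamma'$ is a permutation of $\gamma=(\gamma_1,\dots,\gamma_k)$, then \eqref{tn}, \eqref{tr} and \eqref{ld} give
\begin{equation}\label{nd}
\Theta_\nu(\gamma,\gamma'+\pi)=(-1)^{\binom k2}\prod_{a<b}\frac{[\pi+\gamma_b-\gamma_a][\pi+\gamma_b'-\gamma_a']}{[\gamma_b-\gamma_a]^2}\det_{1\leq a,b\leq k}\big(K(\gamma_a-\gamma_b)\big).
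\end{equation}

Let $x$ and $y$ be joined by a monotone path with angles $\alpha=(\alpha_1,\dots,\alpha_k)$, and let $\mathcal N$ be the number of loops separating them. We regard the path as a slit and use the standard spin representation of link patterns. A pattern $\pi$ on $k$ upper and $k$ lower sides defines a matrix $X_\pi$, with rows and columns indexed by assignments of signs to the upper and lower sides. Its entries are products over the arches. An arch from an upper to a lower side gives $1$ if the two signs agree and $0$ otherwise. Any other arch gives $e^{\ti\pi/6}$ if its signs are $+-$ from left to right, $e^{-\ti\pi/6}$ if they are $-+$, and $0$ if they agree.

Since $e^{\ti\pi/3}+e^{-\ti\pi/3}=1$, matrix multiplication corresponds to concatenation with closed loops erased. In particular, $e_i$ and $R_i$ act on sign sequences. The matrices $X_\pi$ preserve the number $r$ of plus signs. If $\operatorname{Tr}_r$ is the trace on the corresponding subspace, then $\sum_ru^{2r-k}\operatorname{Tr}_rX_\pi$ is evaluated by closing the slit. Each loop separating its endpoints gives a factor $u+u^{-1}$, and every other loop a factor $1$. Hence, with
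$$X(\alpha;\beta)=\sum_\pi\Theta_\pi(\alpha_1,\dots,\alpha_k,\beta_k+\pi,\dots,\beta_1+\pi)\,X_\pi,$$
Theorem \ref{mt} gives
\begin{equation}\label{et}
\mathbb E\big((u+u^{-1})^{\mathcal N}\big)=\sum_{r=0}^ku^{2r-k}\operatorname{Tr}_rX(\alpha;\alpha).
\end{equation}

We compute the traces for generic angles. If $\alpha'$ is a rearrangement of $\alpha$, let $R(\alpha',\alpha)$ be the product of operators $R_i$ that takes $\alpha$ to $\alpha'$ as in \eqref{te}. It is well defined by the Yang--Baxter equation, and
$$X(\alpha';\beta')=R(\alpha',\alpha)X(\alpha;\beta)R(\beta,\beta').$$
For $I\subseteq\{1,\dots,k\}$ with $r$ elements and complement $J$, introduce the row and column vectors
$$\xi_I=\langle+^r-^{k-r}|\,R\big((\alpha_I,\alpha_J),\alpha\big),\qquad\zeta_I=R\big(\alpha,(\alpha_J,\alpha_I)\big)\,|-^{k-r}+^r\rangle.$$
We claim that, for $|I|=|I'|$,
\begin{equation}\label{bo}
\xi_I\zeta_{I'}=\delta_{II'}\prod_{i\in I,\,j\in J}p(\alpha_i-\alpha_j).
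\end{equation}
Indeed, $R_i$ acts as a scalar on two equal signs, so reordering the angles within a block only rescales these vectors. After such reorderings, $(\alpha_{J'},\alpha_{I'})$ is taken to $(\alpha_I,\alpha_J)$ by $|I\cap I'|\,|J\cap J'|$ adjacent transpositions. Moving all plus signs past all minus signs requires $r(k-r)$ of them. This forces $I=I'$, and then every factor $R_i$ must contribute its off-diagonal entry. That proves \eqref{bo}.

It follows that $\operatorname{Tr}_rX=\sum_{|I|=r}\xi_IX\zeta_I/\xi_I\zeta_I$, where
$$\xi_IX(\alpha;\alpha)\zeta_I=\langle+^r-^{k-r}|\,X(\alpha_I,\alpha_J;\alpha_J,\alpha_I)\,|-^{k-r}+^r\rangle.$$
A pattern contributes to this entry only if each arch has exactly one end among the sides $r+1,\dots,r+k$. The only such pattern is $\rho^r\nu$, and its weight is $1$. By \eqref{tc}, the entry equals \eqref{nd} with
$$\gamma=(\alpha_J,\overleftarrow{\alpha_I}+\pi),\qquad\gamma'=(\overleftarrow{\alpha_J},\alpha_I+\pi),$$
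where an arrow denotes reversed order. Inserting this and \eqref{bo} in \eqref{et}, and using $[2\pi+\theta]=[\pi-\theta]$, yields our last result.

\begin{theorem}\label{tt}
In the setting of Theorem \ref{mt}, let $x$ and $y$ be joined by a monotone path with angles $\alpha_1,\dots,\alpha_k$, and write $\theta_{ab}=\alpha_a-\alpha_b$. The number $\mathcal N$ of loops separating $x$ from $y$ satisfies
\begin{multline*}
\mathbb E\big((u+u^{-1})^{\mathcal N}\big)=\prod_{a<b}\frac{[\theta_{ab}+\pi][\theta_{ab}-\pi]}{[\theta_{ab}]^2}\sum_{I\subseteq\{1,\dots,k\}}u^{2|I|-k}\prod_{i\in I,\,j\notin I}\frac{[\theta_{ij}][\pi-\theta_{ij}]}{[\pi+\theta_{ij}]^2}\\
\times\det_{1\leq a,b\leq k}\Big(K\big(\theta_{ab}+\pi\mathbf 1_{a\in I}-\pi\mathbf 1_{b\in I}\big)\Big),
\end{multline*}
where the right-hand side is understood as a limit if some angles coincide. For black vertices $x$ and $y$, the value at $u=\ti$ is $\PP(x\con y)$.
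\end{theorem}

On $\Z^2$, with $y-x=(m,n)$ and $0\leq n\leq m$, one takes $k=2m$, with $m+n$ angles equal to $-\pi/4$ and $m-n$ equal to $\pi/4$. For $k=2$ and $\theta=\theta_{12}$, Theorem \ref{tt} reduces to
$$\PP(x\con y)=1-\sin\frac{\pi-\theta}3\,\sin\frac{\pi+\theta}3\left(\frac9{4\sin^2(\theta/2)}-\frac1{\sin^2(\theta/3)}\right).$$
The cases $\theta=\pi/2$ and $\theta\to0$ give $3/4$ and $11/16$. The cases $\theta=\pi/3$ and $\theta=2\pi/3$ give $0.71427\dots$ and $0.80473\dots$, the nearest-neighbour values for the triangular and hexagonal lattices found in \cite{h}.

\end{document}
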